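# The spectral gap of the open ASEP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic spectral gap of the asymmetric simple exclusion process with open boundaries, for every asymmetry $0\le q<1$ and all boundary rates $\alpha,\beta>0$, $\gamma,\delta\ge0$. In the low and high density phases and on the coexistence line, this proves the formulas predicted by de Gier and Essler, including their dynamical phase transitions. In the maximal current phase, on its boundary and at the triple point, the gap is asymptotic to an explicit positive multiple of $(1-q)L^{-3/2}$. The proof starts from the entangled product vectors of the $q$-Onsager algebra, which identify the gap eigenvector at one parameter point. We then follow that eigenvector through the phase diagram.

## 1. Results

The open ASEP is the Markov chain on $\{0,1\}^L$ in which particles jump to empty neighbouring sites, to the right at rate $1$ and to the left at rate $q\in[0,1)$. They enter and leave at site $1$ at rates $\alpha$ and $\gamma$, and leave and enter at site $L$ at rates $\beta$ and $\delta$. All rates $\alpha,\beta>0$, $\gamma,\delta\ge0$ can be written as
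$$\alpha=\frac{1-q}{(1+a)(1+c)},\quad \gamma=-ac\,\alpha,\quad \beta=\frac{1-q}{(1+b)(1+d)},\quad \delta=-bd\,\beta,$$
with $a,b\ge0$ and $c,d\in(-1,0]$. Put $\mathbf p=(q,a,b,c,d)$. Reflection combined with particle–hole exchange swaps $(a,c)$ and $(b,d)$, so we may assume $a\ge b$.

The *spectral gap* $\Gamma_L$ is the minimum of $-\operatorname{Re}E$ over the nonzero eigenvalues $E$ of the generator. In both theorems $\mathbf p$ is fixed and $L\to\infty$.

**Theorem 1.** *Let $a>1$ and $a\ge b$. Define $\xi>0$ by*
$$a\,\xi_1\xi_2\xi_3=1,\qquad \xi_1=\min\big(\xi,1/(qa)\big),\quad \xi_2=\xi,\quad \xi_3=\max(\xi,b),$$
*where $1/0=\infty$. Then*
$$\Gamma_L\to\Gamma_\infty:=(1-q)\Big(\frac1{1+a}+\sum_{i=1}^3\frac1{1+\xi_i}-2\Big).$$
*If $\xi\notin\{b,1/(qa)\}$ and $j=\#\{i:\xi_i=\xi\}$, then*
$$\Gamma_L=\Gamma_\infty+\frac{(1-q)(j-1)^2\pi^2}{(\xi^{-1}-\xi)L^2}+O(L^{-3}).$$

There are four regimes.

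| Region | $(\xi_1,\xi_2,\xi_3)$ | $j$ |
|---|---|---|
| $b>\max(a^{-1/3},q^2a)$ | $((ab)^{-1/2},(ab)^{-1/2},b)$ | 2 |
| $b<a^{-1/3}$, $a<q^{-3/2}$ | $(a^{-1/3},a^{-1/3},a^{-1/3})$ | 3 |
| $q^{1/2}<b<q^2a$ | $(1/(qa),q/b,b)$ | 1 |
| $b<q^{1/2}$, $a>q^{-3/2}$ | $(1/(qa),q^{1/2},q^{1/2})$ | 2 |

The limit factors as
$$\Gamma_\infty=\frac{(1-q)\,a\prod_{i<l}(1-\xi_i\xi_l)}{(1+a)\prod_i(1+\xi_i)},$$
which is positive for $a>b$. On the coexistence line $a=b>1$ we get $\Gamma_L\sim(1-q)\pi^2/((a-a^{-1})L^2)$.

**Theorem 2.** *Let $a,b\le1$, and let $k\in\{0,1,2\}$ be the number of them equal to $1$. Put $H_\lambda(t)=1+\lambda t^{2-2k}e^{-t^2}$. The system*
$$z^2+2(1-k)\log z=-\log\lambda+(2-k)\pi i,\qquad 2\operatorname{Re}z=I(\lambda):=\frac1{4\pi}\int_{\mathbb R}\log H_\lambda\,dt \tag{1}$$
*has a unique solution $(z_*,\lambda_*)$ with $\operatorname{Re}z,\operatorname{Im}z,\lambda>0$. Moreover*
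$$\frac{L^{3/2}\,\Gamma_L}{1-q}\to\kappa_k:=-\frac13\operatorname{Re}z_*^3-\frac1{8\pi}\int_{\mathbb R}t^2\log H_{\lambda_*}\,dt,\qquad\text{and}\qquad\kappa_k>0 .$$

### Previous work and what is new

De Gier and Essler predicted the formulas of Theorem 1 by Bethe ansatz, first for $q=0$ [6, 7] and then for $q>0$ with $c,d$ small [8]. See [15] for numerical confirmation at $q=0$. For $q=0$ they also found $\kappa_0\approx3.578$ numerically. Godreau and Prolhac [12] derived an exact expression for this constant and treated the edge of the maximal current phase, again for $q=0$. These derivations are not rigorous. In particular, they rely on numerics to decide which solution of the Bethe equations gives the gap.

The best rigorous results I know of, away from special parameter manifolds [13, 18], concern mixing times. These have order

- $L$ in the high and low density phases [11];
- $L^2$ on the coexistence line, for $q=\gamma=\delta=0$ [9];
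- $L^{3/2}$ in the maximal current phase, for $q=\gamma=\delta=0$ [16, 17];
- $L^{3/2}$ at the triple point for $q>0$, under a further condition on the rates [10].

They give lower bounds on $\Gamma_L$ of the inverse orders, but not its asymptotics.

Theorem 1 proves the predictions of [6–8] and removes the restriction on $c,d$. Theorem 2 proves the KPZ dynamical exponent $3/2$ for the gap, with the exact constant, for all $q<1$ and throughout the closed maximal current phase. We do not address the mixing time conjectures of [10, 11].

### Method

Baseilhac, Vinet and Zhedanov [1] build $q$-Onsager operators one tensor factor at a time, using the coaction of the algebra. This produces *entangled products*: product vectors whose factors are $q$-shifted according to the earlier labels. The operators act on them by block tridiagonal or bidiagonal matrices.

We use this idea twice. The site-by-site recursion gives the polynomial structure of the ASEP transfer matrix (§2). Entangled products with a single shift then identify the transfer matrix eigenvalue of the gap state at one point with $abq=1$ (§4). The gap eigenvalue is always simple, so it can be followed continuously. Exact functional relations (§3) control this continuation uniformly in $L$ (§§5–6).

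### Notation

We write $X\simeq Y$ if $X-Y$ is exponentially small in $L$. Set $(x_1,\dots,x_n)_\infty=\prod_i\prod_{l\ge0}(1-q^lx_i)$, and
$$\omega(x)=\prod_{s=a,b,c,d}(1-sx),\quad \tilde\omega(x)=x^4\omega(1/x),\quad \phi(x)=\frac{(1+x)^2}{x},\quad \mathfrak b_y(x)=\frac{1-x/y}{1-xy}.$$
We shall use $|\phi(\rho e^{i\theta})|=\rho+\rho^{-1}+2\cos\theta$ and
$$\mathfrak b_y(x)\mathfrak b_y(1/x)=y^{-2},\qquad \mathfrak b_y(\mp1)=\pm\frac1y,\qquad -\tfrac12(\log\mathfrak b_y)'(-1)=\frac1{1+y}-\frac12 . \tag{2}$$

## 2. The gap state and the transfer matrix

Let $M=m^-_1+\sum_jm_{j,j+1}+m^+_L$ be the generator acting on measures, viewed as vectors in $(\mathbb C^2)^{\otimes L}$. Here
$$m^-=\begin{pmatrix}-\alpha&\gamma\\ \alpha&-\gamma\end{pmatrix},\qquad m^+=\begin{pmatrix}-\delta&\beta\\ \delta&-\beta\end{pmatrix}.$$
The matrix $m$ kills $|00\rangle$ and $|11\rangle$, and equals $\begin{pmatrix}-q&1\\ q&-1\end{pmatrix}$ on $|01\rangle,|10\rangle$.

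**Lemma 3.** *The number $-\Gamma_L$ is an algebraically simple eigenvalue of $M$. It has a left eigenvector $f$ that is a strictly increasing function on $\{0,1\}^L$.*

*Proof.* Under the basic coupling, two configurations that differ at one site form a word in $0,1$ with one symbol $*$. The moves $10\to01$, $1*\to*1$ and $*0\to0*$ have positive rate. So do $0\to1$ at site $1$ and $1\to0$ at site $L$.

These moves take any word to $*0^{L-1}$: fill the sites left of $*$, let those particles pass $*$, and remove all particles. They also take $*0^{L-1}$ to $0^{L-1}*$. By reflection and time reversal, they take $0^{L-1}*$ to any word.

Hence the semigroup maps nonconstant increasing functions to strictly increasing ones. The Perron–Frobenius theorem for cones [20] states that if a matrix maps the nonzero vectors of a proper cone into its interior, then its spectral radius is a simple, strictly dominant eigenvalue with an eigenvector in the interior. Apply it to the cone of increasing functions modulo constants. ∎

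Assume $q>0$ for now. Put $\mu=(1-z)/(1-qz)$ and $\check R(z)=1+\mu m$, and define
$$K^-(z)=(1+az)(1+cz)+(1-z^2)\frac{m^-}{\alpha},\qquad K^+(z)=(1+bz)(1+dz)+(1-z^2)\frac{m^+}{\beta},$$
$$X(z)=\frac{1-qz^2}{1-q^2z^2}\operatorname{diag}(1,q^{-1})\,K^+(qz).$$
Up to normalization these are the standard integrability data of the ASEP [5]. The matrix $\check R$ solves the braided Yang–Baxter equation, and $K^\pm$ solve the reflection equations. Direct computation gives $\check R(z)\check R(1/z)=1$, the same identity for $K^-/((1+az)(1+cz))$ and $K^+/((1+bz)(1+dz))$, and
$$\operatorname{tr}_2\big(X_2(z)\check R_{12}(z^2)\big)=K^+(z). \tag{3}$$
Define
$$U^{(0)}=K^-_1,\qquad U^{(j)}=\check R_{j,j+1}U^{(j-1)}\check R_{j,j+1},\qquad \mathsf t(z)=\operatorname{tr}_{L+1}\big(X_{L+1}U^{(L)}\big).$$
We use Sklyanin's theorem [19, 5] that $[\mathsf t(z),\mathsf t(z')]=0$.

At $z=\pm1$ the matrices $K^\pm$ are scalar and $\check R^2=1$, so $\mathsf t(\pm1)=\omega(\mp1)$. Since $\check R(z)^2$ and $\check R(z^2)$ agree to first order at $z=1$, (3) shows that the derivative of $\mathsf t(z)/\omega(-z)$ at $z=1$ is $-2M/(1-q)$. Thus $\mathsf t$ commutes with $M$.

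Let $\tau(x)$ be the eigenvalue of $\mathsf t(-x)$ on the gap eigenvector. Then
$$\tau(\pm1)=\omega(\pm1),\qquad \Gamma_L=-\frac{1-q}2\,(\tau/\omega)'(-1). \tag{4}$$
Put
$$w=\frac{(1+x)(1+qx)}x,\qquad n(x)=\frac{(1-q^2x^2)(1+qx)^{2L}}{(1-qx^2)\,x^{L+2}},\qquad \nu=abcd\,q^{L-1}.$$

**Lemma 4.** *The function $\tau$ is continuous in $\mathbf p$ and extends continuously to $q=0$. The product $n\tau$ is a real polynomial in $w$ of degree $L+2$ with leading coefficient $\tau(0)=1+\nu$. Moreover*
$$\tau(x)\tau(1/x)=\omega(x)\omega(1/x)+O\big((1+x)^{2L+1}\big)\qquad(x\to-1). \tag{5}$$

*Proof.* Let $U_{00},U_{01},U_{10},U_{11}$ be the blocks of $(1-qz)^{2j}z^{-j}U^{(j)}$ with respect to its last tensor factor. Set
$$\mathcal A=\frac{U_{00}+qz^2U_{11}}{z^2},\qquad \mathcal D=\frac{qU_{00}+U_{11}}z,\qquad (\mathcal B,\mathcal C)=\frac{1-q^2z^2}{z^2}(U_{01},U_{10}).$$
Write $v=(1-z)(1-qz)/z$, which equals $-w$ at $z=-x$, and write $p=1-q$. For $j=0$, the functions $\mathcal A,\mathcal D$ are affine in $v$, while $\mathcal C=v(v+2+2q)$ and $\mathcal B=-ac\,\mathcal C$.

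Multiplying out $\check RU\check R$ gives the step $j\to j+1$, which is the $q$-Onsager coaction in the present gauge (compare [1, §2] and [2]):
$$\mathcal A'=\begin{pmatrix}(v+p)\mathcal A-qp\mathcal D&p\mathcal B\\ p\mathcal C&q(v-p)\mathcal A+p\mathcal D\end{pmatrix},\qquad \mathcal B'=qv\begin{pmatrix}\mathcal B&0\\ p(\mathcal A+\mathcal D)&\mathcal B\end{pmatrix},$$
$$\mathcal D'=\begin{pmatrix}p\mathcal A+q(v-p)\mathcal D&p\mathcal B\\ p\mathcal C&(v+p)\mathcal D-qp\mathcal A\end{pmatrix},\qquad \mathcal C'=v\begin{pmatrix}\mathcal C&p(\mathcal A+\mathcal D)\\0&\mathcal C\end{pmatrix}.$$
So at $j=L$ all four are polynomials in $v$. The operators $\mathcal A,\mathcal D$ have degree at most $L+1$. The coefficients of $v^{L+2}$ in $\mathcal B$ and $\mathcal C$ are $-acq^L$ and $1$, and $\mathcal B$ is divisible by $q$. Finally,
$$(-1)^Ln(-z)\,\mathsf t(z)=(1+bd)\mathcal A+(b+d)\mathcal D+\mathcal C-q^{-1}bd\,\mathcal B .$$
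With Lemma 3, this proves everything except (5).

For (5) we use the standard device of inhomogeneities, as in [3]. Deform the recursion to
$$U^{(j)}=\check R_{j,j+1}(z/\theta_j)\,U^{(j-1)}\,\check R_{j,j+1}(z\theta_j).$$
At $z=\theta_L$, identity (3) gives $\mathsf t(z)=U^{(L-1)}(z)K_L^+(z)$ and $\mathsf t(1/z)=K_L^+(1/z)U^{(L-1)}(1/z)$. Hence $\mathsf t(z)\mathsf t(1/z)-\omega(-z)\omega(-1/z)$ vanishes at $z=\theta_L^{\pm1}$.

By the Yang–Baxter equation, permuting generic $\theta_j$ conjugates $\mathsf t(z)$ by a matrix independent of $z$. So this difference vanishes at every $\theta_j^{\pm1}$. It also vanishes at $z=1$. Now let all $\theta_j\to1$. ∎

## 3. Functional relations

Put $x^*=1/(qx)$. Polynomials in $w$ are exactly the Laurent polynomials invariant under $x\mapsto x^*$. We regard them as functions of $x$, so they satisfy $Q(1/x)=Q(x/q)$. Define
$$\zeta(x)=\tilde\omega(x^*)\frac{n(x^*)}{n(x)}=q^{L-1}\omega(qx)\frac{1-x^2}{1-q^2x^2}\Big(\frac{1+x}{1+qx}\Big)^{2L}.$$
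Then $\zeta\simeq0$ on compact subsets of $|x|<q^{-1/2}$.

We use several times that a meromorphic function invariant under $x\mapsto e/x$, with $e$ constant, cannot have a simple pole at a fixed point $\pm\sqrt e$.

The first relation is the functional form of the Bethe equations of [6].

**Lemma 5.** *There is a nonzero real polynomial $Q$ in $w$, of degree at most $L-1$, such that*
$$\tau(x)Q(x)=\tilde\omega(x)Q(1/x)+\zeta(x)Q(qx). \tag{6}$$

The last term makes sense at $q=0$, because $q^{L-1}w(qx)^l$ is polynomial in $q$ for $l\le L-1$.

*Proof.* By taking limits of normalized solutions, it suffices to treat $q>0$. Write $x=-e^u$ and $\chi=(\tau/\tilde\omega)^{1/2}$ near $u=0$. By (5), $\chi(x)\chi(1/x)=1+O(u^{2L+1})$.

Choose $Q\ne0$ so that the coefficients of $u,u^3,\dots,u^{2L-3}$ in $\chi Q$ vanish. These are $L-1$ linear conditions on $L$ unknowns. We claim that the coefficient of $u^{2L-1}$ also vanishes.

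The function $T_0=n(x)\omega(x)+n(x^*)\omega(x^*)$ is a polynomial in $w$. It has the same leading term as $n\tau$ and the same values at $x=\pm1$. Therefore
$$n\tau-T_0=x^{-2}(1-x^2)(1-q^2x^2)\,S$$
for a polynomial $S$ in $w$ of degree at most $L-1$. Since $\deg SQ\le2L-2$ and $n(x^*)=O(u^{2L+1})$,
$$0=\operatorname*{Res}_{w=0}\frac{SQ\,dw}{w^{2L}}=-\operatorname*{Res}_{u=0}\ \frac{\tau-\omega}{x(1-x^2)\chi}\cdot\chi Q\cdot\frac{du}{\phi^L}.$$
With $\varphi=x^{-2}\tilde\omega\chi$, the first factor equals
$$\frac{\varphi(x)-\varphi(1/x)}{x^{-1}-x}+O(u^{2L}).$$
It is therefore even modulo $u^{2L}$. It is nonzero at $u=0$ by (4), because $\Gamma_L\ne0$. The function $\phi^L$ is even, with a zero of order $2L$. The claim follows.

Thus $\chi Q$ is even modulo $u^{2L}$, so (6) holds modulo $u^{2L}$. It also holds at $x=1$, by (4). Multiply the difference of its two sides by $n$. The result is a polynomial in $w$ of degree at most $2L+1$. Its coefficient of $w^{2L+1}$ is a multiple of $(1+\nu)-\nu-1=0$, and it has $2L+1$ zeros. So it vanishes. ∎

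From now on $L$ is large, so that $0\le\nu\le1/2$. Define $P$ by
$$\binom{P(x)}{P(qx)}=\lim_{l\to\infty}\mathcal M(x)\mathcal M(qx)\cdots\mathcal M(q^lx)\binom11,\qquad \mathcal M(x)=\begin{pmatrix}\tau(x)&-\zeta(x)\tilde\omega(qx)\\1&0\end{pmatrix}.$$
The matrix $\mathcal M(0)$ fixes $(1,1)^T$ and has norm one for the norm $|v_1|+|v_1-v_2|$. So the limit converges geometrically, uniformly over bounded holomorphic families with $q$ bounded away from $1$.

The function $P$ is real and meromorphic, holomorphic in $|x|<1/q$, and continuous in $\mathbf p$. It satisfies
$$P(x)=\tau(x)P(qx)-\zeta(x)\tilde\omega(qx)P(q^2x),\qquad P(0)=1. \tag{7}$$
If $\mathbf p$ converges, $\tau\to\tau_\infty$ and $\zeta\to0$ locally uniformly in a disc about $0$, then $P\to\prod_{l\ge0}\tau_\infty(q^lx)$ there.

**Lemma 6.** *Let $N(x)=(1-x^2)(qax,qbx,qcx,qdx)_\infty$. There are real constants $B$ and $C$, with $C$ linear in the solution $Q$ of (6), such that*
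$$P(x)Q(x)-\tilde\omega(x)P(qx)Q(1/x)=C\,x\,\phi(x)^LN(x), \tag{8}$$
$$P(x)P(1/x)-\omega(x)\omega(1/x)P(qx)P(q/x)=B\,\phi(x)^L(x^2,x^{-2})_\infty . \tag{9}$$

Relation (9) is a form of the Wronskian relation of Lazarescu and Pasquier [14]. For $q=0$ see also [4].

*Proof.* For $q=0$, (8) is (6), and (9) follows by continuity. Let $q>0$.

Let $Y$ be the left side of (8). Equations (6) and (7) give $Y(x)=\zeta(x)Y(qx)$. The function $x\phi^LN$ satisfies the same equation. Their ratio is holomorphic at $0$ and invariant under $x\mapsto qx$, so it is constant.

Let $Z$ be the left side of (9). Equation (7) at $x^*$ reads
$$\tau(x)P(1/x)-\omega(x)\omega(1/x)P(q/x)=\frac{n(x^*)}{n(x)}P(x^*).$$
Combined with (7) at $x$, this gives $Z(x)=\frac{n(x^*)}{n(x)}Z(qx)$. The function $\phi^L(x^2,x^{-2})_\infty$ satisfies the same equation. So their ratio is invariant under $x\mapsto qx$ and under $x\mapsto1/x$.

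By (4), (5) and (7), $Z(1)=0$ and $Z=O((1+x)^{2L+1})$. Hence in $q^{1/2}\le|x|\le q^{-1/2}$ the ratio has at most simple poles, at $\pm1$ and $\pm q^{\pm1/2}$. These are fixed points of its symmetries $x\mapsto1/x$ and $x\mapsto q^{\pm1}/x$. So there are no poles, and the ratio is constant. ∎

## 4. The starting point: entangled products

Let $\mathbf p_0$ be the point $q=\frac14$, $a=3$, $b=\frac43$, $c=d=0$. Here $abq=1$ and $(\xi_1,\xi_2,\xi_3)=(\frac12,\frac12,\frac43)$.

**Proposition 7.** *At $\mathbf p_0$ we have $\Gamma_L=\frac1{112}+\frac{\pi^2}{2L^2}+O(L^{-3})$. Also $\tau\to\omega\,\mathfrak b_3\mathfrak b_{4/3}\mathfrak b_{1/2}^2$ locally uniformly in $|x|<2$.*

*Proof.* Put $e_s=(s,1)^T$ and
$$E_j=e_a^{\otimes j}\otimes e_{qa}^{\otimes(L-j)}\qquad(0\le j\le L).$$
The differences $E_{j-1}-E_j$ have the form of the first layer of the split basis of [1, §5] for spin $1/2$. Normalized to probability measures $\bar E_j$, the $E_j$ are the shock measures of [13].

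*The generator.* Let $\mathsf n=\operatorname{diag}(0,1)$. By telescoping, $M$ is unchanged if we replace $m$ by $m'=m+(1-q)(\mathsf n\otimes1-1\otimes\mathsf n)$ and $m^\pm$ by $m^\pm\pm(1-q)\mathsf n$. The new left and right boundary matrices have eigenvectors $e_a$ and $e_{qa}$, respectively. Also $m'(e_s\otimes e_s)=0$ and
$$m'(e_a\otimes e_{qa})=q\,e_a\otimes e_a-(1+q)\,e_a\otimes e_{qa}+e_{qa}\otimes e_{qa}.$$
It follows that $M$ acts on the $\bar E_j$ as a random walk. For $0<j<L$ its left and right rates are $\ell=q+\alpha=\frac7{16}$ and $\ell'=q+\beta=\frac47$. A one-site computation gives rate $\beta$ for $0\to1$ and rate $\alpha$ for $L\to L-1$.

By Lemma 3, the numbers $s_j=(\ell'/\ell)^{j/2}f(\bar E_{j-1}-\bar E_j)$, $1\le j\le L$, are positive. They satisfy
$$s_{j-1}+s_{j+1}=2(\ell+\ell'-\Gamma_L)s_j,\qquad s_0:=s_1/2,\quad s_{L+1}:=s_L/2 .$$
The unique positive eigenvector of this problem is $s_j\propto\cos(\vartheta(j-\frac{L+1}2))$, where $\vartheta\in(0,\frac\pi{L+1})$ solves $2\cos\frac{(L+1)\vartheta}2=\cos\frac{(L-1)\vartheta}2$. So $\vartheta=\pi/L+O(L^{-2})$ and $\Gamma_L=\frac{113}{112}-\cos\vartheta$. This proves the first claim.

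We have $-\Gamma_Lf(\bar E_L)=\alpha f(\bar E_{L-1}-\bar E_L)\ne0$. So $f_i=f(E_{L-i})/f(E_L)$ is defined, and $f_1$ converges as $L\to\infty$. Since $f_{i+1}+\frac14f_{i-1}=f_i\cos\vartheta$, we get
$$|f_i|\lesssim(1+i)2^{-i},\qquad f_i\to(1+\mathrm{const}\cdot i)\,2^{-i}. \tag{10}$$

*The transfer matrix.* We use the local identities
$$\check R\,(e_{zs}\otimes e_s)=e_s\otimes e_{zs},\qquad \check R\,(e_s\otimes e_{qs})=e_s\otimes e_{qs},\qquad K^-e_{a/z}=\varkappa\, e_{az},$$
where $\varkappa=1+a/z$. They give $U^{(j)}(e_a^{\otimes j}\otimes e_{a/z})=\varkappa\,e_a^{\otimes j}\otimes e_{az}$. We also have
$$e_a=\mu e_{qa}+(1-\mu)e_{a/z},\quad e_{qa}=q\mu e_a+(1-q\mu)e_{qaz},\quad e_{az}=(1-\mu)e_a+\mu e_{qaz}.$$
Induction on the number of sites now yields $U^{(j)}e_a^{\otimes(j+1)}=\Psi_j\otimes e_{qaz}+p_j\,e_a^{\otimes(j+1)}$, where
$$p_{j+1}=q\mu^2p_j+(1-\mu)^2\varkappa,$$
$$\Psi_{j+1}=\mu\Psi_j\otimes e_{qa}+\mu\big[(1-q\mu)p_j+(1-\mu)\varkappa\big]e_a^{\otimes(j+1)}.$$
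Taking the trace in the basis $e_{a/z},e_a$ gives $\mathsf tE_L=(r_1+r_2p_L)E_L+r_3\Psi_L$. Here $r_1,r_2,r_3,p_0,\Psi_0$ are rational functions of $z$, independent of $L$, with finite poles in $\{0,1,\pm4\}$.

For $|z|<2$ we have $|\mu|<2$. Apply $f$, use (10), and sum the resulting series. We find that $\tau(-z)=f(\mathsf tE_L)/f(E_L)$ converges to a rational function. New poles arise only from $\mu=\pm2$, that is, $z=\mp2$. By the maximum principle the convergence extends across $z=0,1$. So the limit $\tau_\infty$ has its finite poles in $\{\pm2,\pm4\}$.

By (4) and Lemma 4, $g=\tau_\infty/\omega$ satisfies $g(x)g(1/x)=1$ and $g(0)=g(\pm1)=1$. Hence $g=\prod\mathfrak b_y$, where $1/y$ runs over the poles of $g$. The values $y=3$ and $y=\frac43$ occur at most once each, and all others lie in $\{\pm\frac12,\pm\frac14\}$.

By (2), the number of factors is even and $\prod y=1$. So the list is empty, or $(3,\frac43,\frac12,\frac12)$, or $(3,\frac43,-\frac12,-\frac12)$. By (2) and (4), only the second is consistent with $\Gamma_L\to\frac1{112}$. ∎

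## 5. Proof of Theorem 1

Let $\mathcal S$ be the line segment from $\mathbf p_0$ to the given parameters. Along it $a>1$ and $a\ge b$. Evaluating the increasing function $a\xi_1\xi_2\xi_3$ at $\xi=1$, and at $\xi=1/b$ when $b>1$, shows that $\xi<1$ and $b\xi\le1$.

Fix $R>1$ smaller than $q^{-1/2}$, $a$, $1/\xi$, $1/|c|$ and $1/|d|$ throughout $\mathcal S$. Put
$$\tau_*=\omega\,\mathfrak b_a\mathfrak b_{\xi_1}\mathfrak b_{\xi_2}\mathfrak b_{\xi_3}.$$
On $|x|\le R$ this is $\prod_i(1-x/\xi_i)$ times a zero-free holomorphic function, and it is continuous in $\mathbf p$.

Fix a small $\eta>0$ depending on $\mathcal S$, and then a much smaller $\varepsilon>0$. For $\mathbf p\in\mathcal S$, call $(L,\mathbf p)$ *good* if $|\tau-\tau_*|\le\varepsilon$ on $|x|\le R$. We will show that goodness improves itself as we move away from $\mathbf p_0$.

For a good pair, call the zeros of $\tau$ in $|x|<1$ *holes*. By Rouché's theorem they lie within $o_\varepsilon(1)$ of the $\xi_i$. Since $\tau(0)>0$ and $\tau(1)=\omega(1)$ has the sign of $b-1$, there are three holes if $b<1$ and two if $b\ge1$. Label them $h_1,h_2,\dots$ in order of decreasing $|\phi|$, and set $h_3=b$ if $b\ge1$. Then $h_i=\xi_i+o_\varepsilon(1)$.

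### 5.1 Limits of good pairs

Take any sequence of good pairs with $L\to\infty$, and any solutions $Q$ of (6) with $\max_{|x|=1}|Q|=1$. Pass to a subsequence along which $\mathbf p$ converges, $h_i\to y_i$, and $\tau\to\tau_\infty$ locally uniformly in $|x|<R$. In statements about limiting objects, $q,a,\dots$ denote the limiting parameters. We have $P\to P_\infty=\prod_l\tau_\infty(q^lx)$.

Evaluating (8) at nonreal points of the unit circle near $1$ gives $\limsup|C|^{1/L}\le1/4$. So we may also assume that $|C|^{1/L}\to1/\phi(r)$ for some $r\in[0,1]$. Let
$$\mathcal G=\{|x|<1:\ |\phi(x)|=\phi(r)\}.$$
When $C\neq0$, the function $V=Q/(Cx\phi^L)$ is holomorphic in the unit disc, and (6) becomes
$$\tau Q=\tilde\omega(x)Q(1/x)+Cx\phi^L\,\omega(qx)\frac{1-x^2}{1-q^2x^2}V(qx). \tag{11}$$

**Lemma 8.** *Along a further subsequence the following hold.*

1. *$\tau\to\omega\,\mathfrak b_a\mathfrak b_{y_1}\mathfrak b_{y_2}\mathfrak b_{y_3}$ uniformly on $|x|\le R$, and $ay_1y_2y_3=1$.*
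2. *$y_2\in\mathcal G$. In particular $r=\xi+o_\varepsilon(1)$, and $C\ne0$ for large $L$.*
3. *Either $y_1\in\mathcal G$, or $y_1=1/(qa)<r$ and $h_1\simeq1/(qa)$. Either $y_3\in\mathcal G$, or $y_3=b>r$ and $h_3\simeq b$.*
4. *On $|x-\xi|\le3\eta$, both $Q(1/x)$ and $V(qx)$ converge uniformly to zero-free functions.*

*Proof.* **The limit of $\tau$.** By (5), $\tau_\infty(x)\tau_\infty(1/x)=\omega(x)\omega(1/x)$. The count of holes applies to $\tau_\infty$ as well, so $y_3=b$ if $b\ge1$ and $|y_3|<1$ otherwise.

The quotient $\tau_\infty/(\omega\mathfrak b_a\prod\mathfrak b_{y_i})$ has no zeros or poles in the unit disc. It equals $1$ at $0$, and it has constant modulus $ay_1y_2y_3$ on the unit circle. So it is identically $1$. This proves part 1, except for uniformity up to $|x|=R$.

**A bound on $Q$.** By symmetry and the maximum principle, $|Q|\le1$ on $1\le|x|\le1/q$. Let
$$\mathcal Z=\{q^lx:\ l\ge0,\ |x|\le1,\ P_\infty(x)=0\}.$$
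This set can accumulate only at $0$. Locally uniformly in $\{0<|x|\le1\}\setminus\mathcal Z$ we have
$$|Q(x)|\lesssim1+|C||\phi(x)|^L. \tag{12}$$
Indeed, solve (8) for $Q(x)$. If $|x|\ge q$, then $|Q(1/x)|\le1$. Otherwise $Q(1/x)=Q(x/q)$ and $|\phi(x/q)|<|\phi(x)|$, and we iterate a bounded number of times. Below, estimates on holomorphic functions are extended across isolated exceptional points by the maximum principle.

**Inside $\mathcal G$.** Let $\mathcal I=\{|x|<1:|\phi(x)|>\phi(r)\}$. It contains $0$ if $r>0$ and is empty if $r=0$. By (12) and the same two cases,
$$Q(1/x)/(Cx\phi^L)\simeq0\quad\text{locally uniformly in }\mathcal I\setminus\{0\}. \tag{13}$$
So (8) gives $V\to V_\infty=N/P_\infty$ in $\mathcal I$, and this limit has no poles there. Up to a holomorphic factor without zeros in the unit disc,
$$V_\infty=\frac{(qax,qbx)_\infty}{(x/y_1,x/y_2,x/y_3)_\infty}.$$
Recall that $\xi_1\le1/(qa)$ and $\xi_1\le\xi\le1/b$. Thus the only zero of the numerator that can be close to $\xi_1$ is $1/(qa)$, and $(qbx)_\infty$ has no zero close to $\xi$.

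Hence $y_1\in\mathcal I$ forces $y_1=1/(qa)$. If $y_2\in\mathcal I$, then also $y_1\in\mathcal I$. The factor $(qax)_\infty$ then cancels, and $y_2$ is a pole, which is impossible. Therefore $y_2\notin\mathcal I$, and $r\le\xi+o_\varepsilon(1)<1/R$.

**Outside $\mathcal G$.** Let
$$\mathcal O=\{0<|x|\le1:|\phi(x)|<\phi(r)\}\cup\{1<|x|<1/q\}.$$
This connected open set contains the unit circle. By (12), we may assume that $Q\to Q_\infty\not\equiv0$ in $\mathcal O$.

Equations (6)–(8) give
$$P(qx)\,\zeta(x)Q(qx)=Cx\phi^LN+\zeta(x)\tilde\omega(qx)P(q^2x)Q(x).$$
Consequently
$$\tau Q-\tilde\omega\,Q(1/x)\simeq0\quad\text{locally uniformly in }\{|x|<q^{-1/2},\ |\phi(x)|<\phi(r)\}. \tag{14}$$

Put $G(x)=(bx,cx,dx)_\infty/(y_1x,y_2x,y_3x)_\infty$. It has no zeros or poles in $|x|\le1$. The formula for $\tau_\infty$ shows that $Q_0=G(1/x)G(qx)$ satisfies $\tau_\infty Q_0=\tilde\omega\,Q_0(1/x)$.

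So $Q_\infty/Q_0$ is invariant under $x\mapsto1/x$ near the unit circle. Its maximum modulus on $1\le|x|\le1/q$ is attained on that circle, by the symmetry $x\mapsto x^*$, or by boundedness at $\infty$ if $q=0$. This is then an interior local maximum. Hence $Q_\infty$ is a nonzero multiple of $Q_0$. Applying (14) on $|x|=R$ completes part 1.

The function $Q_0$ can have no poles in $\mathcal O$. If $b<1$ and $y_3\in\mathcal O$, this forces $y_3=q^lb$ for some $l\ge0$. Since $\xi_3\ge b$, we must have $l=0$. If $y_2\in\mathcal O$, then $b\ge1$ or $y_3\in\mathcal O$. In both cases $y_3=b$, and $y_2$ is an uncancelled pole. So $y_2\in\mathcal G$.

This proves part 2 and the alternatives in part 3. The estimates in part 3 follow by evaluating (14) at $h_3$ when $b<1$, and by evaluating (11) and (13) at $h_1$. In the respective cases the factors $Q(1/h_3)$ and $V(qh_1)$ have nonzero limits.

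**Part 4.** If $|x-\xi|\le3\eta$, then $qx\in\mathcal I$, and $1/x$ or $x/q$ lies in $\mathcal O$. So both functions converge.

The possible zeros of $Q_0(1/x)$ in this disc are the points $q^lb$ with $l\ge1$. They are absent if $y_3=b$. Otherwise $y_3\in\mathcal G$, so $b\le\xi_3=\xi+o_\varepsilon(1)$, and they lie outside the disc.

The possible zeros of $V_\infty(qx)$ are $q^{-l}/b$ and $q^{-l}/a$ with $l\ge2$. The former lie outside the disc. The latter are absent if $y_1=1/(qa)$. Otherwise $1/(qa)\ge\xi_1=\xi+o_\varepsilon(1)$, and they too lie outside. ∎

### 5.2 The equation for the holes

Lemma 8 applies to every sequence, so the following statements hold for all good pairs with $L$ large.

Every nonzero solution of (6) has $C\neq0$. As $C$ is linear in $Q$, the solution is unique up to scale, and $Q/C$ is continuous in $\mathbf p$.

By (11) and part 4, in the disc $\mathcal N=\{|x-\xi|<\eta\}$ the product $\tau Q$ is a zero-free function times
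$$F(x)=(x-b)e^{\psi(x)}-\sigma(1-qax),\qquad \psi=-L\log\phi-\log|C|+O(1).$$
Here $\sigma=\pm1$. The $O(1)$ term is holomorphic, real on the real axis, and uniformly bounded together with its first two derivatives. Both $\sigma$ and $\psi$ are continuous in $\mathbf p$. Since $\psi'=L\frac{1-x}{x(1+x)}+O(1)$, the map $\psi$ is injective on $\mathcal N$, and $\operatorname{Im}\psi(x)\asymp L\operatorname{Im}x$.

There is at most one pair of nonreal holes $h,\bar h$, say with $\operatorname{Im}h>0$. It lies in $\mathcal N$, because two of the $\xi_i$ must then be close to each other, and hence to $\xi_2$. Define
$$\Theta=\operatorname{Im}\psi(h)+\arg(h-b)-\arg(1-qah).$$
The first term is positive, and the other two contributions lie in $[0,\pi)$. The equation $F(h)=0$ gives $e^{i\Theta}=\sigma$.

**Lemma 9.** *If $\mathbf p$ is fixed and $\tau\to\tau_*$ uniformly on $|x|\le R$, then*
$$ah_1h_2h_3\simeq1,\qquad \frac{\Gamma_L}{1-q}\simeq\frac1{1+a}+\sum_i\frac1{1+h_i}-2 .$$

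*Proof.* The function $\tau(x)\tau(1/x)-\omega(x)\omega(1/x)$ is bounded on $1/R<|x|<R$ and has a zero of order at least $2L$. By the Schwarz lemma on the universal cover, it is exponentially small on compact subsets.

The function $\Lambda=\log\big(\tau/(\omega\mathfrak b_a\prod\mathfrak b_{h_i})\big)$ is holomorphic and tends to $0$ on a fixed disc of radius greater than $1$. (For $b=1$, use $\tau(1)=0$.) Near the unit circle,
$$\Lambda(x)+\Lambda(1/x)\simeq2\log(ah_1h_2h_3).$$
Also $\Lambda(0)=\log(1+\nu)\simeq0$. Comparing Laurent coefficients gives $ah_1h_2h_3\simeq1$, and $\Lambda\simeq0$ near the closed unit disc. Now use (2) and (4). ∎

We need two elementary expansions:
$$\frac1{1+\xi e^{i\theta}}+\frac1{1+\xi e^{-i\theta}}=\frac2{1+\xi}+\frac{\xi(1-\xi)}{(1+\xi)^3}\theta^2+O(\theta^4), \tag{15}$$
$$\operatorname{Im}\psi(h)=L\frac{1-\xi}{1+\xi}\theta+O(L^{-1})\quad\text{if } h=\xi e^{i\theta}+O(L^{-2})\text{ with real }\theta=O(L^{-1}). \tag{16}$$

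### 5.3 Continuation

By Proposition 7, $(L,\mathbf p_0)$ is good for large $L$. Let $\mathcal S_L$ be the largest subsegment of good parameters that contains $\mathbf p_0$. It is closed.

At $\mathbf p_0$, write $h_{1,2}=\sqrt{h_1h_2}\,e^{\pm i\theta}$, with $\theta$ real or purely imaginary. Compare Proposition 7 with Lemma 9 and (15). This shows that $\theta$ is real and that $L\frac{1-\xi}{1+\xi}|\theta|\to\pi$. By (16), $\Theta\to2\pi$. Thus $\Theta=2\pi$ and $\sigma=1$ at $\mathbf p_0$. By continuity, $\sigma=1$ on all of $\mathcal S_L$.

On each component of the subset of $\mathcal S_L$ where a nonreal hole exists, $\Theta$ is a constant positive multiple of $2\pi$. A component that does not contain $\mathbf p_0$ has an endpoint at which $\operatorname{Im}h\to0$, and there $\limsup\Theta\le2\pi$. So throughout $\mathcal S_L$, every nonreal hole with $\operatorname{Im}h>0$ satisfies
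$$\Theta=2\pi,\qquad 0<\operatorname{Im}\psi(h)<2\pi,\qquad \operatorname{Im}h=O(1/L). \tag{17}$$

Now apply Lemma 8 to any sequence with $\mathbf p\in\mathcal S_L$. By (17) the $y_i$ are real, so those on $\mathcal G$ equal $r$. We claim that
$$\#\{i:y_i=r\}\le3-\mathbf 1_{b>r}-\mathbf 1_{qar>1}. \tag{18}$$

Choose $\eta'<\eta/2$ so small that neither $b$ nor $1/(qa)$ lies in $0<|x-r|\le\eta'$. Let $\Sigma$ be the preimage under $\psi$ of the rectangle
$$\psi(r-\eta')<\operatorname{Re}\psi<\psi(r+\eta'),\qquad|\operatorname{Im}\psi|<2\pi .$$
Since $\psi/L$ converges to an injective function, $\psi$ maps $\Sigma$ conformally onto this rectangle. The left and right sides of $\Sigma$ shrink to $r-\eta'$ and $r+\eta'$. By (17), $\Sigma$ eventually contains all holes that tend to $r$.

We count the zeros of $F$ in $\Sigma$ by following $\arg F$ along the upper half of $\partial\Sigma$.

- On the right side, $F=(r+\eta'-b)e^\psi(1+o(1))$. The argument starts at $\pi\mathbf 1_{b>r}$ and increases by $2\pi+o(1)$.
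- On the top, $e^\psi>0$, so $\operatorname{Im}F=(e^\psi+qa)\operatorname{Im}x>0$. The argument stays in $(2\pi,3\pi)$.
- On the left side, $F=qa(r-\eta')-1+o(1)$. The argument ends at $3\pi-\pi\mathbf 1_{qar>1}$.

By conjugation symmetry and the argument principle, the number of zeros is the right side of (18). This proves the claim.

Part 3 of Lemma 8 and (18) force $y_1=\min(r,1/(qa))$, $y_2=r$ and $y_3=\max(r,b)$. Since $ay_1y_2y_3=1$, we get $r=\xi$.

By part 1, therefore, $\sup_{|x|\le R}|\tau-\tau_*|\to0$ uniformly over $\mathcal S_L$. For large $L$ this supremum is below $\varepsilon/2$. So $\mathcal S_L$ is open in $\mathcal S$, and $\mathcal S_L=\mathcal S$. Lemma 9 now gives $\Gamma_L\to\Gamma_\infty$.

### 5.4 The second-order term

Let $\xi\notin\{b,1/(qa)\}$. By Lemma 8, $h_i\simeq\xi_i$ whenever $\xi_i\ne\xi$. By Lemma 9, the product of the remaining $j$ holes is $\simeq\xi^j$. This settles the case $j=1$.

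If $j=2$, then $(x-b)(1-qax)<0$ for real $x$ near $\xi$. So $F$ has no real zero there, and the two holes are $\simeq\xi e^{\pm i\theta}$ with $\theta>0$.

If $j=3$, put $\tilde\psi=\psi+\log\frac{x-b}{1-qax}$. Near $\xi$ it is real on the real axis, with $\tilde\psi'\asymp L$ and $\tilde\psi''=O(L)$. So there is one real hole $h'$ and a pair $|h|e^{\pm i\theta}$, and
$$\tilde\psi(h')=0=\operatorname{Re}\tilde\psi(h)=\tilde\psi(|h|)+O(L\theta^2).$$
Hence $h'$ and $|h|$ both equal $\xi+O(L^{-2})$. Their first-order contributions to $\sum(1+h_i)^{-1}$ cancel, because $h'|h|^2\simeq\xi^3$.

In both cases $\Theta=2\pi$ gives $\operatorname{Im}\psi(h)=(j-1)\pi+O(1/L)$. By (16),
$$\theta=\frac{(j-1)\pi(1+\xi)}{L(1-\xi)}+O(L^{-2}). \tag{19}$$
Substituting into (15) and Lemma 9 completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

### 6.1 The limiting system

**Lemma 10.** *System (1) has at most one solution, and any solution has $\kappa_k>0$.*

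*Proof.* Put $\vartheta=\arg z^2\in(0,\pi)$. The imaginary part of the first equation describes the smooth arc
$$|z|^2\sin\vartheta=(2-k)\pi-(1-k)\vartheta .$$
The right side is at least $\vartheta$, so $|z|>1$. Along the arc,
$$\frac{dz}{d\log\lambda}=-\frac1{2(z+(1-k)/z)}$$
has negative real part. So $\operatorname{Re}z$ decreases with $\lambda$, while $I(\lambda)$ increases. This proves uniqueness. The monotone function $\lambda(\vartheta)$ is increasing, since it tends to $\infty$ as $\vartheta\to\pi$.

We have $I(\lambda)\le\lambda/(4\sqrt\pi)$ for $k\le1$, and $I(\lambda)\le\sqrt\lambda/2$ for $k=2$. At $\vartheta=2\pi/3$ one finds $\lambda<9$ and $2\operatorname{Re}z>3/2\ge I(\lambda)$. So a solution has $\vartheta>2\pi/3$. Write it as $z=u+iv$, and put $A=v^2-u^2$. Then $A>|z|^2/2>1.2$.

Suppose $u\le1/2$. Then $v\ge\operatorname{Im}z^2$, so $v\ge\pi$ if $k\le1$. If $k=2$, then $v\ge\vartheta>2$, and hence $v\ge\vartheta\ge2\arctan4>2.65$. In every case $\log\lambda=A+(k-1)\log|z|^2>7$. Then
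$$8\pi u=\int\log H_\lambda\,dt\ge\int_{-2}^2\big(7+(1-k)\log t^2-t^2\big)dt>20,$$
a contradiction. So $u>1/2$.

Finally, using $\log H_\lambda\le H_\lambda-1$ on $t^2>A$,
$$8\pi\kappa_k=\int\Big(A+\frac23u^2-t^2\Big)\log H_\lambda\,dt\ \ge\ \frac{16\pi}3u^3-|z|^{2k-2}\int_0^\infty s(A+s)^{1/2-k}e^{-s}ds .$$
For $k=0,1,2$ the subtracted term is at most $\sqrt{A+2}/A$, $A^{-1/2}$ and $2A^{-1/2}$, respectively. Each is below $2$, while $16\pi u^3/3>2\pi/3$. ∎

### 6.2 An integral formula

Fix $a,b\le1$ and consider the path $\mathbf p(s)=(sq,a,b,sc,sd)$, $0\le s\le1$. Fix $\rho\in(q,1)$ and a small $\varepsilon>0$. From now on $q,c,d$ denote the values along the path. Put $P_0=(ax,bx,cx,dx)_\infty$, and consider two conditions.

**(G1)** $|P-P_0|\le\varepsilon$ on $|x|\le\rho$.

**(G2)** $B>0$, and $P$ has exactly two zeros $h_i=e^{-2z_i/\sqrt L}$ in $|x|<1$, with $z_1,z_2$ real or complex conjugate.

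Assume (G2), and assume either (G1) or $s=0$. Then $P(qx)$ and $1/P(qx)$ are uniformly bounded on a fixed disc of radius greater than $1$. Put $g(x)=P(x)/(\omega(x)P(qx))$. Relation (9) becomes
$$H(x):=g(x)g(1/x)=1+\lambda\,(\phi/4)^{L+1}\big(L(1-\phi/4)\big)^{1-k}J(x). \tag{20}$$
Here $\lambda$ is a positive multiple of $B$, fixed by the normalization $J(1)=1$. The functions $J^{\pm1}$ are holomorphic and uniformly bounded on a fixed annulus around the unit circle, and positive on the circle.

The Poisson–Jensen formula gives
$$g(x)=\prod_{i=1}^2\frac{h_i-x}{1-h_ix}\ \exp\Big(\frac1{4\pi}\int_{-\pi}^\pi\frac{e^{i\theta}+x}{e^{i\theta}-x}\log H(e^{i\theta})\,d\theta\Big). \tag{21}$$
Substitute $\theta=2t/\sqrt L$. The condition $g(0)=1$ becomes
$$z_1+z_2=\frac1{4\pi}\int_{|t|<\pi\sqrt L/2}\log H\,dt . \tag{22}$$
By (4) and (7), $\Gamma_L=-\frac{1-q}2(\log g)'(-1)$. We may differentiate (21) at $-1$, since $\log H$ vanishes there to high order. Subtracting (22) divided by $\sqrt L$, we obtain
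$$\frac{2\Gamma_L}{1-q}=\sum_i\Big(\tanh\frac{z_i}{\sqrt L}-\frac{z_i}{\sqrt L}\Big)-\frac1{4\pi\sqrt L}\int\tan^2\Big(\frac t{\sqrt L}\Big)\log H\,dt . \tag{23}$$

On the circle, $\phi/4=\cos^2(t/\sqrt L)\le e^{-t^2/L}$ and $L(1-\phi/4)\asymp t^2$. Suppose $\lambda\to\lambda_\infty\in[0,\infty]$. By dominated convergence, or by Fatou's lemma if $\lambda_\infty=\infty$, (22) gives
$$z_1+z_2\to I(\lambda_\infty),\qquad\text{where } I(\infty)=\infty. \tag{24}$$

Suppose further that $(z_1,z_2,\lambda)\to(z_*,\bar z_*,\lambda_*)$. Then (23) gives $L^{3/2}\Gamma_L/(1-q)\to\kappa_k$. Also (21) gives $g\to1$ on $|x|\le\rho$. Since $g(0)=1$,
$$P/P_0=\prod_{l\ge0}g(q^lx)\to1\quad\text{uniformly on }|x|\le\rho. \tag{25}$$
It remains to prove (G1), (G2) and this convergence of $(z_1,z_2,\lambda)$.

### 6.3 The totally asymmetric case

Let $q=c=d=0$, and temporarily allow all $a,b\ge0$. Then $P=\tau$ is a polynomial. With $\ell_y(\phi)=(1+y)^2-y\phi$, relation (9) reads
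$$\tau(x)\tau(1/x)=\Pi(\phi):=\ell_a(\phi)\ell_b(\phi)+B\phi^{L+1}(4-\phi).$$
If $B=0$, then $\deg\tau\le2$. As $\tau$ agrees with $\omega$ at $0$ and $\pm1$, this gives $\tau=\omega$ and $\Gamma_L=0$, which is false. So $B\ne0$, and $\phi$ maps the zeros of $\tau$ bijectively to the roots of $\Pi$, with multiplicity.

For a root with $\operatorname{Im}\phi>0$, put
$$\Theta'=(L+1)\arg\phi+\arg(\phi-4)-\arg\ell_a-\arg\ell_b .$$
All four contributions are nonnegative, the first is positive, and $e^{i\Theta'}=\operatorname{sgn}B$.

At $(a,b)=(4,2)$, §5 shows that $\tau$ has exactly two zeros in the unit disc, and (19) gives $L\arg\phi\to\pi$ for the one with $\operatorname{Im}\phi>0$. At $\phi(\xi)$ we have $\ell_b<0<\ell_a$. So $\Theta'=2\pi$ and $B>0$ for large $L$. Fix such an $L$. By continuity, $B>0$ for all $a,b\ge0$.

Let $\phi_y=(1+y)^2/y\in[4,\infty]$. The polynomial $\Pi$ is positive on $[0,4)$. It has exactly one root in $[4,\min(\phi_a,\phi_b)]$, where $\Pi'<0$. Call this simple root the *edge root*. All other nonnegative roots exceed $\max(\phi_a,\phi_b)$.

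So the zeros of $\tau$ other than the edge zero never meet the unit circle, and exactly two of them, $h_1$ and $h_2$, lie inside it. We claim that for all $a,b\ge0$:

> either $h_1,h_2$ are both positive, or they are nonreal conjugates with $\Theta'=2\pi$.

This property is closed in $(a,b)$. Indeed, $\Theta'=2\pi$ implies $0<\arg\phi<2\pi/(L+1)$, so a real limit of such roots is nonnegative, and hence greater than $4$. The property is also open, since a nonreal root near $(4,\infty)$ has $0<\Theta'\le2\pi+o(1)$ and $\Theta'\in2\pi\mathbb Z$. It holds at $(4,2)$, so the claim follows.

Return to fixed $a,b\le1$. If $k\ge1$, the edge zero is $x=1$. If $k=0$, then $\tau(0),\tau(1)>0$, so by parity the edge zero is not in $(0,1)$. Thus (G2) holds.

Write $\phi(h_i)=4e^{w_i/L}$ with $|\operatorname{Im}w_i|<2\pi$. We show that the $w_i$ stay bounded. At $h_i$ we have $H=0$ and
$$|\phi|+|\phi-4|=4\cosh\big(2\operatorname{Re}z_i/\sqrt L\big). \tag{26}$$
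When $|\operatorname{Re}w_i|$ is large we also have $1\le L|1-\phi/4|\le|w_i|\max(1,|\phi|/4)$. The function $J$ is the product of $\ell_y(4)/\ell_y(\phi)$ over those $y=a,b$ that are less than $1$.

- Suppose $\operatorname{Re}w_i\to+\infty$ along a subsequence. Then $|J|\gtrsim|\phi|^{-2}$, so (20) gives $\lambda\to0$. But (26) gives $\operatorname{Re}z_i\to\infty$, contradicting (24).
- Suppose $\operatorname{Re}w_i\to-\infty$. Then $|J|\le1$, so (20) gives $\lambda\to\infty$. But the two holes are conjugate, with $|\phi|\le4$ and $\arg\phi=O(1/L)$. So (26) bounds $\operatorname{Re}z_1=\operatorname{Re}z_2$, again contradicting (24).

Hence the $w_i$ are bounded, $z_i^2-w_i\to0$, and $\lambda$ is bounded by (24). Pass to limits along a subsequence. By Hurwitz's theorem, the limits $w_1,w_2$ are roots, counted with multiplicity, of
$$1+\lambda(-w)^{1-k}e^w\quad(k\le1),\qquad\text{or}\qquad w-\lambda e^w\quad(k=2).$$
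Therefore $\lambda>0$ and $w_i\notin(-\infty,0]$.

If $k=2$ and the limits are real, then $\lambda\le1/e$ and $\max w_i\ge1$. This contradicts $z_1+z_2=I(\lambda)\le\sqrt\lambda/2$. If $k\le1$, real holes would have $\phi>\max(\phi_a,\phi_b)>4$, contradicting boundedness of the $w_i$.

So the holes are nonreal for large $L$. Label them so that $\operatorname{Im}w_1>0$. The limit of $\Theta'=2\pi$ is
$$\operatorname{Im}w_1+(1-k)\arg w_1=(2-k)\pi,$$
which also excludes a real limit when $k\le1$. Together with (24), this shows that the limit $(z_1,\lambda)$ solves (1).

Thus (1) has a solution. By Lemma 10, $(z_1,\lambda)\to(z_*,\lambda_*)$ at $s=0$. By (25), (G1) holds there for large $L$.

### 6.4 Continuation in $q,c,d$

Let $\mathcal T_L$ be the set of $s\in[0,1]$ at which (G1) and (G2) hold, with $z_2=\bar z_1$ and $|z_1-z_*|\le\varepsilon$. By §6.3, $0\in\mathcal T_L$ for large $L$.

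Take any sequence $s\in\mathcal T_L$ with $L\to\infty$ and $z_1\to z$. The equation $H(h_1)=0$ shows that $\lambda$ has a limit in $(0,\infty)$, and that $1+\lambda(-z^2)^{1-k}e^{z^2}=0$ in the limit. So the first equation of (1) holds modulo $2\pi i$. It holds exactly, because $\varepsilon$ is small. The second equation is (24). By Lemma 10, the limit is $(z_*,\lambda_*)$.

With (25), it follows that for large $L$, everywhere on $\mathcal T_L$, both defining inequalities hold with $\varepsilon/2$, and $\lambda>\lambda_*/2$.

On the unit circle, (9) says
$$|P(x)|^2=|\omega(x)P(qx)|^2+B\phi^L|(x^2)_\infty|^2 .$$
Under (G1) and $B>0$, the function $P$ therefore has no zero on the circle if $k=0$, and only a simple zero at $x=1$ if $k\ge1$. So its number of zeros in the open disc is locally constant in $s$.

Hence $\mathcal T_L$ is both open and closed, and $\mathcal T_L=[0,1]$. Taking $s=1$ in §6.2 proves Theorem 2. ∎
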